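\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\newcommand{\kk}{\Bbbk}
\newcommand{\mf}{\mathfrak}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{On coherence of polynomial rings over one-dimensional domains}
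\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study how coherence passes from a commutative ring to its polynomial rings. For every $r\geq 0$ we construct a one-dimensional local domain $R$ such that $R[x_1,\dots,x_n]$ is coherent exactly when $n\leq r$. In particular, coherence of $R[x]$ does not imply coherence of $R[x,y]$. We also show that the integral closure of a one-dimensional coherent domain need not be a Pr\"ufer domain, even if all of its polynomial rings are coherent. This answers a question of Vasconcelos. The examples are unions of Noetherian domains, and their coherence is decided by the eventual vanishing of a Tor group.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the oldest problems about coherent rings is to find out how much of the Hilbert basis theorem holds for them. Soublin \cite{So70} showed that the polynomial ring over a coherent ring need not be coherent, and Alfonsi \cite{Al81} gave an example which is a local domain of weak dimension two. On the positive side, a commutative ring $R$ is called \emph{stably coherent} if $R[x_1,\dots,x_n]$ is coherent for every $n$. Noetherian rings and semihereditary rings are stably coherent, as are coherent rings of global dimension two \cite{GV76}; an account is given in \cite[Chapter 7]{Gl89}.

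In these results, coherence either fails at the first variable or does not fail at all. This leads to the following long-standing question, see \cite{Gl89,Gl92}.

\begin{question}\label{q:stable}
Let $R$ be a commutative ring such that $R[x]$ is coherent. Is $R[x,y]$ coherent? Equivalently, must every such $R$ be stably coherent?
\end{question}

We show that the answer is no, and that no finite number of variables is enough to detect stable coherence.

\begin{thm}\label{thm:main}
Let $\kk$ be a countable field and let $r\in\NN\cup\{\infty\}$. There is a one-dimensional local domain $R$, which is a $\kk$-algebra with residue field $\kk$, such that for all $n\in\NN$,
\[ R[x_1,\dots,x_n]\text{ is coherent}\iff n\leq r. \]
\end{thm}

The case $r=1$ settles Question \ref{q:stable}. The case $r=0$ shows that a coherent domain of Krull dimension one need not be stably coherent.

The same rings bear on a second problem. By the Krull--Akizuki theorem, the integral closure of a one-dimensional Noetherian domain is a Dedekind domain. Vasconcelos asked whether the coherent version of this is true, see \cite{Gl92,CG00}.

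\begin{question}\label{q:vas}
Is the integral closure of a one-dimensional coherent domain, in its field of fractions, a Pr\"ufer domain?
\end{question}

Without coherence there are classical counterexamples, such as $\kk+t\,\kk(z)[[t]]$, but that ring is not coherent. To our knowledge, neither Question \ref{q:stable} nor Question \ref{q:vas} has previously been answered.

\begin{thm}\label{thm:prufer}
For every $r$, the ring in Theorem \ref{thm:main} may be chosen so that its integral closure is not a Pr\"ufer domain. In particular, Question \ref{q:vas} has a negative answer even for stably coherent domains.
\end{thm}

Our use of Tor vanishing has a parallel in work of Sierra and Timmins \cite{ST26} on enveloping algebras and idealisers. They prove coherence by identifying the obstruction to finite generation with a sequence of $\Tor_1$ groups, and showing that almost all of them vanish \cite[Subsection 5.3]{ST26}. They disprove coherence by exhibiting one ideal with an unending supply of new relations, as for the shift algebra \cite[Proposition 3.3]{ST26}. We make both things happen in a single ring.

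That ring is a union of two-dimensional Noetherian local domains $A_i$. The inclusions are not flat, so the usual result on direct limits \cite[Lemma 2.1]{ST26} does not apply. Instead, the relevant Tor group of a module vanishes precisely when the module has no torsion at the maximal ideal. Coherence of $R[x_1,\dots,x_n]$ then means that every finitely-generated $A_i[x_1,\dots,x_n]$-module eventually loses its torsion, see Theorem \ref{thm:criterion}.

We have a great deal of control over what one inclusion does to this torsion: it can be replaced by any submodule or quotient defined by linear equations, see Corollary \ref{cor:definable}. We fix a module in $r+1$ variables whose torsion depends on $r+1$ algebraically independent parameters. The torsion of a module in $r$ variables depends on at most $r$ parameters, and this difference allows us to remove the second while preserving the first.

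Several ingredients have precedents elsewhere. Building a ring by a countable sequence of modifications, each performing one task, follows Hochster \cite{Ho75}. Infinite affine blowups were studied by Artin, Small and Zhang \cite{ASZ99}. Our definable submodules are the pp-definable subgroups of model theory \cite{Pr09}, and Proposition \ref{prop:lower} is suggested by the theory of endofinite modules \cite{CB92}. The subquotient $H(T)$ of subsection \ref{ss:nonflat} is the one appearing in Adelman's free abelian category \cite{Ad73}. We use no results from these five sources.

Coherence is unaffected by passing to the algebraic closure of the base field \cite[Lemma 2.4]{ST26}. Our examples show that transcendental extensions behave differently.

\begin{corollary}\label{cor:field}
If $r$ is finite, the ring in Theorem \ref{thm:main} may be chosen so that, in addition, $R\otimes_\kk\kk(x_1,\dots,x_{r+1})$ is not coherent.
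\end{corollary}

Our construction relies on singular rings and on the countability of $\kk$, so it leaves the following cases open.

\begin{question}
Does Question \ref{q:stable} have a positive answer for rings of finite weak dimension? Does it have a positive answer for $\mathbb C$-algebras?
\end{question}

The paper is organised as follows. Section \ref{s:background} contains two preliminary lemmas, and the criterion for coherence is proved in Section \ref{s:limits}. In Section \ref{s:extensions} we construct the extensions that make up our rings. In Section \ref{s:separating} we use them to distinguish $r$ variables from $r+1$, and we prove the results stated above in subsection \ref{ss:proofs}.

\emph{Generative AI use.} This article was written by an AI model.

\section{Background and notation}\label{s:background}

All rings are commutative algebras over a countable field $\kk$, and $\otimes$ without a subscript is taken over $\kk$. The set $\NN$ contains $0$. We use two standard facts, for which see \cite[Chapter 2]{Gl89}. A ring is coherent if and only if every homomorphism between finitely-generated free modules has finitely-generated kernel. Coherence descends along faithfully flat homomorphisms.

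For a Noetherian local ring $(A,\mf m)$ and an $A$-module $M$, we write
\[ \Gamma(M)=\{v\in M\mid \mf m^Nv=0\text{ for some }N\}. \]
When several local rings are present, $\Gamma(M\otimes_AA')$ always refers to the maximal ideal of $A'$. Modules are not assumed to be finitely-generated.

\begin{lemma}\label{lem:depth}
Let $(A,\mf m)$ be a Noetherian local ring, and let $\Phi$ be an $\ell\times\ell$ matrix over $A[Z]$ such that the coefficients of $\det\Phi$ generate an $\mf m$-primary ideal. If $\Gamma(M)=0$, then $\Phi$ is injective on $M[Z]^\ell$, and its cokernel has no non-zero element killed by a power of $(\mf m,Z)$.
\end{lemma}
\begin{proof}
The associated primes of $M[Z]$ are the ideals $\mf p[Z]$ with $\mf p$ associated to $M$. None of these $\mf p$ is $\mf m$, so $\det\Phi$ lies in no associated prime of $M[Z]$. Hence $\det \Phi$, and therefore $\Phi$, acts injectively.

Let $H^i$ denote local cohomology at $(\mf m,Z)$. Clearly $H^0(M[Z])=0$. Since $M[Z]/ZM[Z]=M$ and $H^0(M)=0$, multiplication by $Z$ is injective on $H^1(M[Z])$. This module is $Z$-power torsion, so it is zero. The long exact sequence now shows that $H^0$ of the cokernel of $\Phi$ vanishes.
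\end{proof}

The next lemma is used only to ensure that our rings are domains.

\begin{lemma}\label{lem:irreducible}
Let $D$ be a domain whose field of fractions $L$ is finitely-generated and not algebraic over $\kk$. Let $\mf b$ be a non-zero ideal of $D$, and let $X$ be an $n\times n$ matrix over $L$. There is a matrix $\Psi$ with entries in $\mf b$ such that the characteristic polynomial of $X+\Psi$ is irreducible over $L$.
\end{lemma}
\begin{proof}
Choose $\xi\in D$ transcendental over $\kk$, and a discrete valuation $v$ of $L$ with value group $\ZZ$ and $v(\xi)<0$. The monoid $v(D\setminus\{0\})$ generates the group $\ZZ$ and contains a negative integer, so it contains all sufficiently negative integers. The same is then true of $v(\mf b\setminus\{0\})$.

For large $N$, let $\Psi$ have entries from $\mf b$ of value $-N$ in the positions $(i,i+1)$, an entry from $\mf b$ of value $-N-1$ in position $(n,1)$, and zeros elsewhere. Extend $v$ to an algebraic closure of $L$. After conjugation by a diagonal matrix whose entries have values in $[0,1]$, the $n$ non-zero entries of $\Psi$ all have value $-N-1/n$. If $N$ is large enough, the entries of the conjugate of $X$ have strictly larger values. So $X+\Psi$ is conjugate to a scalar of value $-N-1/n$ times a matrix which is invertible over the valuation ring. Its eigenvalues therefore have value $-N-1/n$, and so have degree at least $n$ over $L$.
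\end{proof}

Taking $X=0$ gives monic irreducible polynomials of every positive degree whose other coefficients lie in $\mf b$.

\section{Coherence of direct limits}\label{s:limits}

In this section we describe the chains of rings that we use, and determine when their unions are coherent.

\subsection{Admissible extensions}

\begin{defn}
A \emph{stage} is a two-dimensional Cohen--Macaulay local domain $(A,\mf m)$, essentially of finite type over $\kk$ and with residue field $\kk$, together with a valuation $\nu:\Frac(A)^\times\to\mathbb Q$ which is non-negative on $A$ and positive on $\mf m$.

An \emph{admissible extension} is a local inclusion of stages $A\subseteq A'$, compatible with the valuations, such that for every $A$-module $M$,
\[ \Gamma(M)=0\implies \Tor_1^A(M,A')=0\ \text{ and }\ \Gamma(M\otimes_AA')=0. \]
\end{defn}

The valuation is needed only for Theorem \ref{thm:prufer}. The vanishing of $\Tor_1^A(M,A')$ says that a free presentation $F_2\to F_1\to F_0\to M\to 0$ stays exact after tensoring with $A'$. It follows that a composite of admissible extensions is admissible.

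\begin{lemma}\label{lem:torsion}
If $A\subseteq A'$ is admissible, then $\Gamma(M\otimes_AA')\cong\Gamma(\Gamma(M)\otimes_AA')$, naturally in $M$.
\end{lemma}
\begin{proof}
Let $\overline M=M/\Gamma(M)$, so that $\Gamma(\overline M)=0$. Then
\[ 0\to\Gamma(M)\otimes_AA'\to M\otimes_AA'\to\overline M\otimes_AA'\to0 \]
is exact, and $\Gamma$ vanishes on the last term.
\end{proof}

\subsection{A criterion for coherence}

In this subsection, $A_0\subseteq A_1\subseteq\cdots$ is a chain of admissible extensions whose union $R$ has Krull dimension one. Note that $R$ is a local domain with residue field $\kk$.

\begin{lemma}\label{lem:tor}
For every $A_i$-module $M$, we have $\Tor_1^{A_i}(M,R)=0$ if and only if $\Gamma(M)=0$.
\end{lemma}
\begin{proof}
Write $A=A_i$. If $\Gamma(M)=0$, then $\Tor_1^A(M,A_j)=0$ for all $j\geq i$, and so $\Tor_1^A(M,R)=0$. This applies in particular to submodules of free modules. Hence $\Tor_2^A(-,R)=0$, and $\Tor_1^A(-,R)$ is left exact.

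If $\Gamma(M)\neq0$, then $\kk=A/\mf m$ embeds in $M$. So it is enough to show that $\Tor_1^A(\kk,R)\neq0$. Let $c,t$ be a system of parameters of $A$, which is a regular sequence. The Koszul complex gives
\[ \Tor_1^A(A/(c,t),R)\cong\{v\in R/cR\mid tv=0\}. \]
This is non-zero, because $R$ is a one-dimensional local domain and so $t$ is nilpotent in the non-zero ring $R/cR$. As $A/(c,t)$ has finite length, we conclude that $\Tor_1^A(\kk,R)\neq0$.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $S$ be a $\kk$-algebra essentially of finite type. The ring $R\otimes S$ is coherent if and only if, for every $i$ and every finitely-generated $A_i\otimes S$-module $M$, there is $j\geq i$ with $\Gamma(M\otimes_{A_i}A_j)=0$.
\end{thm}
\begin{proof}
Let $\delta$ be a matrix over the Noetherian ring $A_i\otimes S$, with cokernel $M$. For $j\geq i$, let $K_j$ be the kernel of $\delta$ over $A_j\otimes S$, and let $M_j=M\otimes_{A_i}A_j$. The kernel $K_\infty$ of $\delta$ over $R\otimes S$ is the union of the $K_j$, each of which is finitely-generated. Thus $K_\infty$ is finitely-generated if and only if $K_\infty=RK_j$ for some $j$.

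Extend $\delta$ to a free resolution of $M_j$ over $A_j\otimes S$. This is also a free resolution over $A_j$, so
\[ K_\infty/RK_j\cong\Tor_1^{A_j}(M_j,R). \]
By Lemma \ref{lem:tor}, this vanishes exactly when $\Gamma(M_j)=0$. Every matrix over $R\otimes S$ is defined over some $A_i\otimes S$, and every finitely-generated $A_i\otimes S$-module is the cokernel of a matrix. The result follows.
\end{proof}

\section{Constructing admissible extensions}\label{s:extensions}

We now give two constructions. The first enlarges the torsion of a module, and the second replaces it by a subquotient. Throughout this section, $(A,\mf m)$ is a stage with valuation $\nu$ and field of fractions $L$, and $J$ is an $\mf m$-primary ideal.

\subsection{A flat extension}

For $s\in\NN$, let $\Lambda=\kk[\eps_0,\dots,\eps_s]/(\eps_0,\dots,\eps_s)^2$.

\begin{proposition}\label{prop:flat}
There is an admissible extension $A\subseteq A'$ with $A'/JA'\cong(A/J)\otimes\Lambda$, such that
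\[ \Gamma(M\otimes_AA')\cong\Gamma(M)\otimes\Lambda, \]
naturally for $A$-modules $M$ with $J\Gamma(M)=0$.
\end{proposition}
\begin{proof}
Choose $0\neq c\in J$. By Lemma \ref{lem:irreducible}, there is a monic polynomial over $A$ of degree $s+2$ which is irreducible over $L$. Let $\theta$ be a root, and put
\[ A'=A+cA[\theta]\subseteq L(\theta). \]
This is a domain, and is a free $A$-module with basis $1,c\theta,\dots,c\theta^{s+1}$. The product of any two of the elements $c\theta^i$ lies in $cA'$. So $A'/JA'\cong(A/J)\otimes\Lambda$, with $c\theta^{i+1}$ corresponding to $\eps_i$.

It follows that $A'$ is local with residue field $\kk$, and is Cohen--Macaulay of dimension two. Any extension of $\nu$ to $L(\theta)$ is non-negative on $\theta$, and hence positive on the maximal ideal of $A'$. Since $A'$ is free over $A$ and $\mf mA'$ is primary to the maximal ideal, $\Gamma(M\otimes_AA')=\Gamma(M)\otimes_AA'$ for every $M$. The remaining assertions follow.
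\end{proof}

\subsection{A non-flat extension}\label{ss:nonflat}

Fix matrices $d_2:A^{n_2}\to A^{n_1}$ and $d_1:A^{n_1}\to A^{n_0}$ with $n_1\geq1$. We do not assume that $d_1d_2=0$. For an $A$-module $T$, let
\[ H(T)=\Ker d_1/(\Ker d_1\cap\im d_2), \]
where the kernel and image are taken in $T^{n_1}$.

Let $\ell=n_2+2n_1+n_0$, and define an $\ell\times\ell$ matrix $\phi=\phi_0+Z\phi_1$ over $A[Z]$ by
\[ \phi(q_2,q_1,w_1,w_0)=(0,\,0,\,d_2q_2+Zq_1,\,d_1q_1). \]
Here $q_i$ and $w_i$ are vectors of length $n_i$. Both $\phi_0$ and $\phi_1$ are strictly lower triangular.

\begin{lemma}\label{lem:pencil}
The $Z$-power torsion submodule of the cokernel of $\phi$ on $T[Z]^\ell$ is naturally isomorphic to $H(T)$.
\end{lemma}
\begin{proof}
The cokernel is $T[Z]^{n_2+n_1}\oplus W$, where $W$ is the quotient of $T[Z]^{n_1}\oplus T[Z]^{n_0}$ by the elements $(d_2q_2+Zq_1,d_1q_1)$. The first summand has no $Z$-torsion.

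For $q\in\Ker d_1\subseteq T^{n_1}$, let $[q]\in W$ be the class of $(q,0)$. Then $Z[q]=0$. If $q\in\im d_2$, then $[q]=0$. Conversely, if $[q]\in ZW$, then comparing constant terms shows that $q\in\im d_2$. So $H(T)$ embeds in $W$, and its image meets $ZW$ trivially.

Now suppose that $Z(w_1,w_0)=(d_2q_2+Zq_1,d_1q_1)$, and write $q_i=q_i(0)+Zq_i'$. Constant terms give $d_2q_2(0)=0$ and $d_1q_1(0)=0$. Dividing by $Z$, we get
\[ (w_1,w_0)=(q_1(0),0)+(d_2q_2'+Zq_1',\,d_1q_1'). \]
Thus the kernel of $Z$ on $W$ is exactly $H(T)$. As it meets $ZW$ trivially, it is the whole $Z$-power torsion submodule.
\end{proof}

\begin{proposition}\label{prop:nonflat}
Let $0\neq c_0\in\mf m$. There is an admissible extension $A\subseteq A'$ such that $\mf m\subseteq\sqrt{c_0A'}$ and
\[ \Gamma(M\otimes_AA')\cong H(\Gamma(M)) \]
as $A$-modules, naturally for $A$-modules $M$ with $J\Gamma(M)=0$.
\end{proposition}
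\begin{proof}
We first deform $\phi$ to a matrix with irreducible determinant. Choose $0\neq c\in J\cap c_0A$, and $t\in J$ such that $c,t$ is a system of parameters. Replacing $t$ by a power, we may assume that $\nu(t)>\nu(c)$.

Let $G=cI+\phi_1$, which has determinant $c^\ell$. By Lemma \ref{lem:irreducible}, there is a matrix $\Psi$ with entries in $c^{\ell+1}A$ such that $G^{-1}(tI+\phi_0)+\Psi$ has irreducible characteristic polynomial. Define
\[ \Phi=\phi+(t+cZ)I+G\Psi=G\big(ZI+G^{-1}(tI+\phi_0)+\Psi\big),\qquad h=\det\Phi. \]
Then $h$ is irreducible in $L[Z]$, of degree $\ell$ and with leading coefficient $c^\ell$. Since $\phi$ is strictly triangular,
\begin{equation}\label{eq:h}
h\equiv(t+cZ)^\ell\pmod{c^{\ell+1}A[Z]}.
\end{equation}
The coefficients of $h$ therefore lie in $J$, and generate an ideal containing $c^\ell$ and $t^\ell$. So Lemma \ref{lem:depth} applies both to $\Phi$ and to the $1\times1$ matrix $h$. In particular, the modules
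\[ B=A[Z]/(h),\qquad N=\coker\big(\Phi:A[Z]^\ell\to A[Z]^\ell\big) \]
have free resolutions of length one over $A[Z]$, given by $h$ and $\Phi$. The lemma also shows that if $\Gamma(M)=0$, then
\begin{equation}\label{eq:stable}
\Tor_1^A(M,B\oplus N)=0\quad\text{and}\quad M\otimes_A(B\oplus N)\text{ has no }(\mf m,Z)\text{-power torsion}.
\end{equation}

Next we make $B\oplus N$ into a domain. For $0\neq e\in\mf m$ we have $\Gamma(A/eA)=0$, since $A$ is Cohen--Macaulay of dimension two. So \eqref{eq:stable} shows that $B$ and $N$ are torsion-free over $A$. Hence $B$ is a domain with field of fractions $L'=L[Z]/(h)$. The $B$-module $N$ embeds in $N\otimes_AL$, which has dimension $\ell$ over $L$, and thus dimension one over $L'$. Therefore $N$ is isomorphic to an ideal $\mf a$ of $B$.

By Lemma \ref{lem:irreducible}, we may choose $w$ of degree two over $L'$ with $w^2=e_1w+e_0$, where $e_0,e_1\in cB$. Let
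\[ C=B\oplus\mf aw\subseteq L'(w). \]
Since $(\mf aw)^2\subseteq cC$, this is a subring, and $C\cong B\oplus N$ as $A[Z]$-modules. Moreover, $C/(\mf m,Z)C$ is the direct sum of $\kk$ and an ideal of square zero. So there is a unique prime $\mf n$ of $C$ containing $(\mf m,Z)$, and it has residue field $\kk$. We define $A'=C_{\mf n}$.

We check that $A'$ is a stage. It is the localisation of the finite $A[Z]$-module $C$ at $(\mf m,Z)$. It is thus killed by $h$, and has projective dimension one, over the three-dimensional Cohen--Macaulay ring $A[Z]_{(\mf m,Z)}$. So it is Cohen--Macaulay of dimension two. Extend $\nu$ to $L'(w)$. By \eqref{eq:h}, the non-leading coefficients of the monic polynomial $h/c^\ell$ have positive value, so the image of $Z$ has positive value. Then $e_0$ and $e_1$, and hence $w$, have positive value. Thus $\nu$ is non-negative on $C$ and positive on $\mf n$.

For any $M$, the module $\Gamma(M\otimes_AA')$ is the $(\mf m,Z)$-power torsion submodule of $M\otimes_AC$. So \eqref{eq:stable} shows that the extension is admissible. By \eqref{eq:h} we have $t^\ell\in cA'$, and so $\mf m\subseteq\sqrt{cA'}\subseteq\sqrt{c_0A'}$.

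Finally, suppose that $T=\Gamma(M)$ is killed by $J$. Then $h$ acts as zero on $T[Z]$, and $\Phi$ acts as $\phi$ on $T[Z]^\ell$. Hence
\[ T\otimes_AC\cong T[Z]\oplus\coker\big(\phi:T[Z]^\ell\to T[Z]^\ell\big). \]
By Lemma \ref{lem:pencil}, its $(\mf m,Z)$-power torsion submodule is $H(T)$. Lemma \ref{lem:torsion} completes the proof.
\end{proof}

\subsection{Definable submodules}

\begin{defn}
Let $\gamma:A^n\to A$ and $\delta:A^n\to A^m$ be matrices. For an $A$-module $T$, put
\[ D(T)=\{\gamma v\mid v\in T^n,\ \delta v=0\}\subseteq T. \]
We call any rule $D$ of this form a \emph{definable submodule}.
\end{defn}

\begin{corollary}\label{cor:definable}
Let $D$ be a definable submodule, let $F$ be either $T\mapsto D(T)$ or $T\mapsto T/D(T)$, and let $0\neq c_0\in\mf m$. There is an admissible extension $A\subseteq A'$ such that $\mf m\subseteq\sqrt{c_0A'}$ and $\Gamma(M\otimes_AA')\cong F(\Gamma(M))$ as $A$-modules, naturally for $M$ with $J\Gamma(M)=0$.
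\end{corollary}
\begin{proof}
By Proposition \ref{prop:nonflat}, it is enough to write $F$ in the form $H$. For $D(T)$, take $n_1=n+1$ and
\[ d_1(v,w)=(\delta v,\,w-\gamma v),\qquad d_2(v)=(v,0). \]
Then $(v,w)\mapsto w$ induces $H(T)\cong D(T)$. For $T/D(T)$, take $n_1=1+m$ and
\[ d_1(w,z)=z,\qquad d_2(v)=(\gamma v,\,\delta v). \]
Then $\Ker d_1=T\oplus0$, and its intersection with $\im d_2$ is $D(T)\oplus0$.
\end{proof}

\section{Separating $r$ variables from $r+1$}\label{s:separating}

In the first two subsections $r$ is finite, and we put $s=r+1$. Let
\[ P=\kk[u_0,\dots,u_s],\qquad K=\kk(x_1,\dots,x_s),\qquad x_0=1. \]
The torsion that we will preserve is the $P\otimes K$-module
\[ \Theta=K\oplus K,\qquad u_i(\alpha,\beta)=(0,x_i\alpha). \]

\subsection{Four operations on modules}

For a $P$-module $T$, write $\soc T=\bigcap_i\Ker u_i$ and $\rad T=\sum_iu_iT$. Define
\begin{align*}
F_1(T)&=T\big/\textstyle\sum_iu_i(\Ker u_0),\\
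F_2(T)&=\{v\in T\mid u_iv\in u_0T\text{ for all }i\},\\
F_3(T)&=(T/\soc T)\oplus\rad T,\quad\text{where }u_i(\bar v,w)=(0,u_iv).
\end{align*}

The fourth operation depends on a non-zero polynomial $f=\sum_ef_ex^e\in\kk[x_1,\dots,x_s]$, where $e$ ranges over $\{0,\dots,N\}^s$ for some chosen $N$. For $e\neq0$, let $i(e)$ be the least index $i$ with $e_i>0$, and let $e^-$ be obtained from $e$ by subtracting $1$ from that entry. Define
\[ F_f(T)=\Big\{\sum_ef_ev_e\ \Big|\ v_e\in T,\ \ u_0v_e=u_{i(e)}v_{e^-}\text{ for all }e\neq0\Big\}. \]

We refer to $F_1$, $F_2$, $F_3$ and the $F_f$ as the \emph{basic operations}. If a ring $S$ acts on $T$, commuting with $P$, then it acts on each $F(T)$. As an $S$-module, $F(T)$ is then a subquotient of $T\oplus T$, and $F$ commutes with localisation of $S$.

\begin{lemma}\label{lem:theta}
For every basic operation $F$, we have $F(\Theta)\cong\Theta$ as $P\otimes K$-modules.
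\end{lemma}
\begin{proof}
In $\Theta$ we have $\Ker u_0=\soc\Theta=\rad\Theta=u_0\Theta$. This gives the result for $F_1$, $F_2$ and $F_3$. For $F_f$, take $v_e=x^ev$ with $v\in\Theta$ arbitrary. This shows that $F_f(\Theta)$ contains $f(x)\Theta=\Theta$.
\end{proof}

The next result is the only place where we use that $r<s$.

\begin{proposition}\label{prop:lower}
Let $Q=\kk(z_1,\dots,z_d)$ be a rational function field with $d\leq r$. Let $T$ be a non-zero $P\otimes Q$-module which is finite-dimensional over $Q$ and is killed by every $u_iu_j$. Then $\dim_QF(T)<\dim_QT$ for some basic operation $F$.
\end{proposition}
\begin{proof}
Since $\rad T\subseteq\soc T$, no basic operation increases the dimension of $T$. Suppose that none of $F_1$, $F_2$, $F_3$ decreases it. Then, respectively,
\[ \Ker u_0=\soc T,\qquad \rad T=u_0T,\qquad \rad T=\soc T. \]
So $u_0$ induces a bijection from $V=T/\soc T$ to $\soc T$, and $V\neq0$. Let $\xi_i$ be the $Q$-linear endomorphism $u_0^{-1}u_i$ of $V$, for $1\leq i\leq s$.

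Fix a basis of $V$, and let $g\in\kk[z_1,\dots,z_d]$ be a common denominator for the entries of the $\xi_i$. For $e\in\{0,\dots,N\}^s$, let $\xi^e=\xi_1^{e_1}\cdots\xi_s^{e_s}$. The matrices $g^{sN}\xi^e$ have polynomial entries of degree $O(N)$, so they lie in a $\kk$-vector space of dimension $O(N^d)$. There are $(N+1)^s$ of them, and $s>d$. Hence for large $N$ there is a non-trivial relation $\sum_ef_e\xi^e=0$ with coefficients in $\kk$.

Let $f=\sum_ef_ex^e$. If $(v_e)$ satisfies the equations defining $F_f(T)$, then by induction on $e$ the image of $v_e$ in $V$ is $\xi^e\bar v_0$. Therefore $F_f(T)\subseteq\soc T\neq T$.
\end{proof}

\subsection{Removing torsion}

\begin{defn}
A \emph{marked stage} is a stage $(A,\mf m)$ together with a choice of elements $u_0,\dots,u_s\in\mf m$. These elements make every $A$-module into a $P$-module. An admissible extension of marked stages is not required to respect the markings.
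\end{defn}

\begin{lemma}\label{lem:realise}
Let $A$ be a marked stage, $J$ an $\mf m$-primary ideal and $F$ a basic operation. There is a marked admissible extension $A'$ such that $\Gamma(M\otimes_AA')\cong F(\Gamma(M))$ as $P$-modules, naturally for $A$-modules $M$ with $J\Gamma(M)=0$.
\end{lemma}
\begin{proof}
The operations $F_2$ and $F_f$ are definable submodules, and $F_1$ is the quotient by a definable submodule. For these we apply Corollary \ref{cor:definable} and keep the same marking.

For $F_3$, we first pass to the extension $A^\flat$ of Proposition \ref{prop:flat}. Write $\eps_0,\dots,\eps_s$ also for lifts to $A^\flat$ of the generators of $\Lambda$. The torsion $T=\Gamma(M)$ is replaced by $T\otimes\Lambda$, which is killed by $JA^\flat$. Consider the definable submodule over $A^\flat$ consisting of all elements
\[ z+\sum_j\eps_jz_j,\quad\text{where }u_iz=0\text{ for all }i,\ \text{ and }\sum_ju_jz_j=\sum_j\eps_jz_j'\text{ for some }z_j'. \]
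On $T\otimes\Lambda$, its value is
\[ (\soc T\otimes1)\oplus\Big\{\sum_jv_j\otimes\eps_j\ \Big|\ \sum_ju_jv_j=0\Big\}. \]
The quotient is $(T/\soc T)\oplus\rad T$, on which $\eps_i$ acts by $(\bar v,w)\mapsto(0,u_iv)$. So we apply Corollary \ref{cor:definable} to $A^\flat$ and $JA^\flat$, and mark the resulting stage by $\eps_0,\dots,\eps_s$.
\end{proof}

We now choose the start of our chain. Let $A_0=\kk[a,b]_{(a,b)}$, with maximal ideal $\mf m_0$ and the $\mf m_0$-adic order valuation. Let $A_1$ be the extension given by Proposition \ref{prop:flat} for $J=\mf m_0$. Then $A_1/\mf m_0A_1\cong\Lambda$, and we mark $A_1$ by lifts $u_i$ of the $\eps_i$. Define the finitely-generated $A_1[x_1,\dots,x_s]$-module
\[ E=\Lambda[x_1,\dots,x_s]/(\eps_i-x_i\eps_0\mid 1\leq i\leq s). \]

\begin{defn}
A marked admissible extension $A$ of $A_1$ is \emph{live} if
\[ \Gamma(E\otimes_{A_1}A)\otimes_{\kk[x_1,\dots,x_s]}K\cong\Theta \]
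as $P\otimes K$-modules.
\end{defn}

The stage $A_1$ is itself live, since $\Gamma(E)=E$ and $E\otimes_{\kk[x_1,\dots,x_s]}K\cong K[\eps_0]/(\eps_0^2)$.

\begin{proposition}\label{prop:remove}
Let $A$ be a live stage, let $n\leq r$, and let $M$ be a finitely-generated $A[y_1,\dots,y_n]$-module. There is a live admissible extension $A'$ of $A$ with $\Gamma(M\otimes_AA')=0$.
\end{proposition}
\begin{proof}
Let $T=\Gamma(M)$. By Noetherianity, some $\mf m$-primary ideal $J$ kills both $T$ and $\Gamma(E\otimes_{A_1}A)$. In particular, $T$ is finitely-generated over $\kk[y_1,\dots,y_n]$. By Lemmas \ref{lem:realise} and \ref{lem:theta}, for any basic operation $F$ we can pass to a live extension in which $T$ is replaced by $F(T)$. Naturality ensures that this respects the actions of the $x_i$ and the $y_i$. We may repeat this, choosing a new $J$ each time. It is therefore enough to find a finite sequence of basic operations taking $T$ to zero.

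Applying $F_3$ once, we may assume that every $u_iu_j$ kills $T$. All basic operations preserve this property. Suppose that $T\neq0$, and let $d\leq r$ be its Krull dimension over $\kk[y_1,\dots,y_n]$. By Noether normalisation, $T$ is finitely-generated over a polynomial subring $\kk[z_1,\dots,z_d]$ of $\kk[y_1,\dots,y_n]$. The same is true of every module obtained from $T$ by basic operations.

Let $Q=\kk(z_1,\dots,z_d)$. By repeated use of Proposition \ref{prop:lower}, a finite sequence of basic operations takes $T$ to a module $T'$ with $T'\otimes_{\kk[z_1,\dots,z_d]}Q=0$. Then $T'$ is either zero or of dimension less than $d$, and we conclude by induction on $d$.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:field}]
Suppose first that $r$ is finite. By a \emph{task} for a stage $(A,\mf m)$ we mean either a non-zero element $c_0\in\mf m$, or a matrix over $A[y_1,\dots,y_n]$ for some $n\leq r$. A task for $A$ is also a task for every admissible extension of $A$. If $A$ is live, we \emph{perform} a task by passing to a live admissible extension $A'$, as follows.
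\begin{itemize}
\item For an element $c_0$, apply Corollary \ref{cor:definable} with $F$ the identity and with $J$ killing $\Gamma(E\otimes_{A_1}A)$, and keep the same marking. Then $\mf m\subseteq\sqrt{c_0A'}$.
\item For a matrix with cokernel $M$, apply Proposition \ref{prop:remove}. Then $\Gamma(M\otimes_AA')=0$.
\end{itemize}
Since $\kk$ is countable, each stage has only countably many tasks. We list the tasks of each stage when it is constructed, and work through these lists diagonally. This gives a chain of live stages $A_1\subseteq A_2\subseteq\cdots$ in which every task for every $A_i$ is performed at some step $A_j\subseteq A_{j+1}$ with $j\geq i$. Let $R$ be the union. It is a local domain with residue field $\kk$, and is not a field.

Let $c_0\neq0$ and $g$ lie in the maximal ideal of $R$. Both lie in some $A_i$, and performing the task $c_0$ for $A_i$ gives $g\in\sqrt{c_0R}$. So the maximal ideal is the only non-zero prime of $R$, and $R$ has dimension one. Thus Theorem \ref{thm:criterion} applies to our chain.

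The tasks of the second kind show that $R[y_1,\dots,y_n]$ is coherent for all $n\leq r$. On the other hand, every $A_j$ is live. So $\Gamma(E\otimes_{A_1}A_j)$ is non-zero for all $j$, and remains non-zero after localising from $\kk[x_1,\dots,x_s]$ to $K$. Taking $S=\kk[x_1,\dots,x_s]$ and $S=K$ in Theorem \ref{thm:criterion}, we find that neither $R[x_1,\dots,x_s]$ nor $R\otimes K$ is coherent. By faithful flatness, $R[x_1,\dots,x_n]$ is not coherent for any $n\geq s=r+1$.

If $r=\infty$, we start from $A_0$ and omit the markings and the module $E$. We allow matrices in any finite number of variables as tasks. Every task is performed using Corollary \ref{cor:definable} with $F=0$, where for a matrix with cokernel $M$ we choose $J$ to kill $\Gamma(M)$. The same argument shows that the union is one-dimensional and stably coherent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prufer}]
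Let $R$ be any of the rings just constructed, and let $\overline R$ be its integral closure. The valuations of the stages combine to a valuation of $\Frac(R)$, whose valuation ring $V$ dominates $R$ and contains $\overline R$. This valuation extends the order valuation of $\kk[a,b]_{(a,b)}$. Hence $a/b\in V$, and the image of $a/b$ in the residue field of $V$ is transcendental over $\kk$.

Let $\mf p$ be the centre of $V$ on $\overline R$. If $\overline R$ were a Pr\"ufer domain, then $\overline R_{\mf p}$ would be a valuation ring dominated by $V$, with the same field of fractions, and so $\overline R_{\mf p}=V$. But $\mf p$ lies over the maximal ideal of $R$, so $\overline R/\mf p$ is algebraic over $\kk$. This is a contradiction.
\end{proof}

We finish by noting that the stably coherent example can be made quite concrete.

\begin{example}
When $r=\infty$, the matrix $\phi$ and the module $N$ in Proposition \ref{prop:nonflat} are not needed. With $c$ and $t$ chosen as in its proof, let $A'$ be the localisation of
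\[ A[t/c]\cong A[Z]/(cZ-t) \]
at $(\mf m,Z)$. This is a stage, and the extension is admissible by Lemma \ref{lem:depth}. We have $t\in cA'$. If $JT=0$, then $T\otimes_AA[t/c]=T[Z]$ has no $Z$-torsion. So these extensions perform every task. It follows that there is a one-dimensional stably coherent local domain $R$ with
\[ \kk[a,b]\subseteq R\subseteq\kk(a,b) \]
whose integral closure is not a Pr\"ufer domain.
\end{example}

\end{document}
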